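# Polylogarithmic Online Survivable Network Design for Pairs and Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

In the online Survivable Network Design Problem (SNDP), a graph with $n$ vertices, $m$ edges, and nonnegative edge costs is known in advance. Each request names two vertices and a requirement $r$, and the algorithm must buy edges until these vertices are joined by $r$ edge-disjoint paths. Previous competitive ratios either grow linearly with the largest requirement $k$ or allow the algorithm to provide fewer paths than requested.

We give a randomized $\log^{O(1)}m$-competitive algorithm that meets every requirement in full, for arbitrary pairs and arbitrary requirements. On simple graphs, the ratio is polylogarithmic in $n$ and independent of $k$. This improves the $\widetilde O(k\log^3 n)$ bound of Gupta, Krishnaswamy, and Ravi for large $k$ and answers a question of Hajiaghayi and Seddighin (2026). The result extends to Restricted Group SNDP, where a request names two sets and some vertex of the first must become $r$-edge-connected to some vertex of the second. The algorithm uses exponential preprocessing time.

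Our main ingredient is an exchange lemma. Among sufficiently many instances that share a short description, either the solution of one splits into local parts at almost no extra cost, or one instance becomes cheaper once the solutions of the others are bought.

## 1 Introduction

The *Survivable Network Design Problem* (SNDP) asks for a cheapest subgraph in which prescribed pairs of vertices are joined by prescribed numbers of edge-disjoint paths. Every edge can be bought only once. Offline, Jain [Jai01] gave a $2$-approximation, regardless of how large the requirements are.

In online SNDP, the graph $G=(V,E)$ and the costs are known, and requests $(s,t,r)$ arrive over time. After each request, the bought edges must contain $r$ edge-disjoint $s$–$t$ paths, and no purchase can be undone. A randomized algorithm is *$\rho$-competitive* if, on every feasible request sequence fixed in advance, its expected cost is at most $\rho$ times the offline optimum.

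If all requirements equal one, the optimal ratio is $\Theta(\log n)$ [IW91, BC97]. For requirements up to $k$, Gupta, Krishnaswamy, and Ravi [GKR12] obtained the ratio $\widetilde O(k\log^3n)$. No known lower bound grows with $k$, and Naor, Umboh, and Williamson [NUW22] asked whether even $O(\log n)$ is possible. So far, polylogarithmic ratios for all $k$ have required giving up connectivity. Dehghani et al. [DEH+18] lose a factor of about $2$ in the number of paths. Recently, Hajiaghayi and Seddighin [HS26] reduced this loss to $1+\varepsilon$, and they left open whether a polylogarithmic ratio is possible with no loss.

A second question concerns requests that offer a choice. In *Restricted Group SNDP*, a request $(V_1,V_2,r)$ with disjoint $V_1,V_2\subseteq V$ is served if some $s\in V_1$ and some $t\in V_2$ are joined by $r$ edge-disjoint paths. The rooted case has been studied offline [GKR10, CDE+18]. We know of no previous online algorithm for general requirements.

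### 1.1 Our Results

Our main result replaces the factor $k$ by a polylogarithmic one.

**Theorem 1.** *There is a randomized $\log^{O(1)}m$-competitive algorithm for online SNDP on multigraphs with $m$ edges.*

Repeated requests can be ignored, so there are at most $n^2m$ of them. Hence Theorem 1 is a special case of the next result.

**Theorem 2.** *There is a randomized algorithm for online Restricted Group SNDP with competitive ratio $\log^{O(1)}m\cdot\log(N+1)$, where $N$ is the number of requests.*

The algorithm serves every request with certainty and needs to know neither $k$ nor $N$. Both theorems concern the competitive ratio only. The preprocessing takes exponential time, and the exponent of the logarithm is a large absolute constant that we do not optimize. Table 1 compares the bounds.

| | Requests | Connectivity loss | Competitive ratio |
|---|---|---|---|
| [GKR12] | pairs | none | $\widetilde O(k\log^3n)$ |
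| [DEH+18] | pairs, equal requirements | $2$ | $O(\log^2n)$ |
| [HS26] | pairs | $1+\varepsilon$ | $O(\varepsilon^{-1}\log n\log^2m)$ |
| **Theorem 1** | pairs | **none** | $\log^{O(1)}m$ |
| **Theorem 2** | groups | **none** | $\log^{O(1)}m\cdot\log(N+1)$ |

*Table 1: Competitive ratios against the optimum for the full requirements.*

### 1.2 Technical Overview

**A tree of purchases.** From $G$ and its costs alone, we construct a rooted tree of quasi-polynomial size and polylogarithmic depth whose nodes are edge sets. Every solution of every instance can be imitated by a subtree at polylogarithmic overhead, so that each request is served by the edges on two root paths. The online problem then becomes a covering problem on this tree.

**The obstacle.** We would like to obtain the subtree by dividing the requests recursively. However, the parts may share expensive edges. On a cycle with requirement $2$, each single request needs the entire cycle. Even a constant loss per level of the recursion is too much.

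**Certificates.** We first arrange the requests in a hierarchy of *blocks*. Each block has a *certificate*, an edge set that serves it once a few *anchor* vertices are identified. On the cycle, the certificate of an arc is the arc itself, and the anchors are its ends. All certificates are charged directly to the optimum, so their overhead does not accumulate. The remaining cost comes from cuts that separate anchors. A tree of such cuts has few leaves and thus consists mostly of long paths.

**Exchanging solutions.** Consider several instances whose blocks have the same anchors. Suppose that none becomes much cheaper when the solutions of the others are bought. Then each has a nearly tight cut that the other solutions barely cross. We take one such cut per block, each from a different instance, and uncross them. Because one further instance barely crosses these cuts, they divide its solution into almost disjoint local parts. This loses only a factor $1+O(1/\log m)$.

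Consequently, every instance that cannot yet be divided is improved by an edge set from a short list. After polylogarithmically many improvements, it can be divided. These lists form the tree of purchases.

### 1.3 Related Work

**Online network design.** Naor, Umboh, and Williamson [NUW22] improved the bound of [GKR12] for $k=2$ through online tree augmentation. Like them, we use heavy paths [ST83]. Naor, Panigrahi, and Singh [NPS11] treated pairs of groups with requirement one. Unlimited computation does not by itself give polylogarithmic ratios, since these are impossible in directed graphs [HLMT26].

**Group connectivity.** The rooted restricted problem has polylogarithmic approximations for $k=2$ [GKR10] and for bounded $k$ and treewidth [CDE+18]. Räcke's trees were applied in [CGL15, CLLZ22] to a different variant, in which the paths may end at different vertices of a group. Our results do not cover that variant.

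**Techniques.** Our rounding combines the tree rounding of Garg, Konjevod, and Ravi [GKR00] with the online treatment of junctions by Chakrabarty, Ene, Krishnaswamy, and Panigrahi [CEKP18]. We also use a sampling argument in the style of Clarkson and Shor [CS89], and random terminal subsets as in Chuzhoy and Khanna [CK12].

## 2 Preliminaries

**Graphs and cuts.** We assume that $G$ is connected and that $m$ exceeds a large constant. We write *polylog* for a quantity bounded by $\log^{O(1)}m$.

Edge sets are identified with their incidence vectors, and $\vee$ denotes the coordinatewise maximum. The cost function $c_Z$ agrees with the given costs $c$ outside $Z\subseteq E$ and is zero on $Z$. We write $F[W]$ for the edges of $F$ with both ends in $W$.

Let $\partial S$ be the set of edges with exactly one end in $S$. For a capacity vector $y$, let $d_y(S)=y(\partial S)$. Let $\lambda_y(s,t)$ be the minimum of $d_y$ over the sets that separate $s$ and $t$, with $\lambda_y(s,s)=\infty$. A set $S$ is *deficient in $y$* for a *demand* $(s,t,r)$ if it separates $s$ and $t$ and $d_y(S)<r$. The vector $y$ *serves* the demand if no set is deficient. A set *splits* $R\subseteq V$ if it contains some but not all vertices of $R$.

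We freely use that $d_y$ is symmetric and submodular and that $\lambda_y(s,t)\ge\min\{\lambda_y(s,p),\lambda_y(p,t)\}$. Flows are identified with their edge loads. A unit flow between distributions $\mu$ and $\mu'$ on $V$ puts load at least $|\mu(S)-\mu'(S)|$ on $\partial S$.

**Terminals.** For every $v\in V$ and $r\le m$, attach a new vertex $v_r$ to $v$ by $r$ parallel edges of cost zero. The demand $(s,t,r)$ is equivalent to $(s_r,t_r,r)$. From now on, $G$ and $m$ refer to this polynomially larger graph.

We call the new vertices *terminals* and write $r_u$ for the degree of a terminal $u$. A *pair* $(s,t)$ consists of two terminals with $r_s=r_t$ and stands for the demand $(s,t,r_s)$. An edge set $H$ *connects* a terminal $u$ *to* a vertex $p$ if $\lambda_H(u,p)\ge r_u$.

**Known tools.** We use the following results, where $\alpha\ge24$ is a suitable polylog integer.

* **(T1)** [GH61] Every capacity vector has a *Gomory–Hu tree* on $V$. The weight of a tree edge is the capacity of the cut it induces, and a lightest edge on the $s$–$t$ path induces a minimum $s$–$t$ cut.
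* **(T2)** [Jai01] If $y\in[0,1]^E$ serves a set of demands, then so does a subset of its support of cost at most $2c(y)$.
* **(T3)** [Mad78] For $F\subseteq E$ and $X\subseteq V$, there is a capacitated multigraph $F'$ on $X$ with $\lambda_{F'}=\lambda_F$ on $X$. Each of its edges corresponds to a path in $F$ with the same ends, and the paths through any edge of $F$ have total capacity at most one. (Double all edges, split off the vertices outside $X$, and halve.) Thus capacities on $F'$ have an *image* in $F$.
* **(T4)** [Räc08, AF09, ABN08] Every connected capacitated multigraph on at most $|V|$ vertices has a random spanning tree with the following property. If each edge sends its capacity along the tree path between its ends, then the expected load of every edge is at most $\alpha$ times its capacity.
* **(T5)** [Räc02, BKR03] The vertices of a connected graph $F$ can be partitioned recursively into *clusters*, reaching singletons within $O(\log m)$ levels, so that the following holds. Each cluster $C$ has a distribution $\mu_C$ on $C$. If $C$ has parent $C^\uparrow$, there is a unit flow $f_C$ from $\mu_C$ to $\mu_{C^\uparrow}$ in $F[C^\uparrow]$. On every edge, $\sum_Cd_F(C)f_C\le\alpha$.

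In the usual statement of (T5), a vertex $v\in C$ has weight $w_C(v)$, the number of its edges that leave the child of $C$ containing $v$. The demands $w_C(u)w_C(v)/w_C(C)$ can be routed inside $C$ with polylog congestion. Our form follows by taking $\mu_C$ proportional to $w_C$ and routing $f_C$ via the inner end of a random edge leaving $C$.

We also need the familiar disjointness of isolating cuts (see, e.g., [LP20]).

**Lemma 3.** *Suppose that each of the sets $S_1,\dots,S_j$ contains a vertex $s_i$ that lies in no other of these sets. Then there are disjoint sets $S_i'$ with $s_i\in S_i'\subseteq S_i$ and $d_y(S'_i)\le d_y(S_i)$.*

*Proof.* Let $S'_i$ be an inclusion-minimal minimizer of $d_y$ among the subsets of $S_i$ that contain $s_i$. The inequality $d_y(S'_i\setminus S'_l)+d_y(S'_l\setminus S'_i)\le d_y(S'_i)+d_y(S'_l)$ shows that both differences are minimizers too. Hence $S'_i\cap S'_l=\emptyset$. ∎

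**Reduction to plans.** A *menu* assigns to every $Z\subseteq E$ a family $\mathcal M(Z)$ of supersets of $Z$. A *plan from $Z$* is a rooted tree whose nodes $\nu$ carry edge sets $Z_\nu$. The root carries $Z$, and a child $\nu$ of $\nu'$ carries a member of $\mathcal M(Z_{\nu'})$ and costs $c(Z_\nu\setminus Z_{\nu'})$. The cost of a plan is the total cost of its nodes.

A *junction plan* is a plan from $\emptyset$ with further plans attached. A plan attached below $\nu$ starts from $Z_\nu$. Its root is called a *junction* and has a *center* $p\in V$. A junction plan *handles* a pair if, within one attached plan, each of the two terminals is connected to the center by the set of some node.

**Theorem 4.** *There is a menu with $|\mathcal M(Z)|\le2^{\mathrm{polylog}}$ for all $Z$ such that, for every $F\subseteq E$, some junction plan of polylog depth and cost at most $\mathrm{polylog}\cdot c(F)$ handles all pairs that $F$ serves.*

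**Proposition 5.** *Theorem 4 implies Theorem 2.*

We prove Proposition 5 in Appendix A. The next two sections prove Theorem 4.

## 3 From Hierarchies to Plans

### 3.1 Hierarchies

We run the same argument in two modes. In *pair mode*, an *item* is a pair. In *rooted mode*, an item is a single terminal.

**Definition 6 (Hierarchy).** Let $D$ be a set of items whose terminals have degrees in $[r_0,\bar r)$, where $r_0$ is a power of $3/2$ and $\bar r=3r_0/2$. An *$L$-hierarchy* on $D$ is a rooted tree whose nodes, called *blocks*, are nonempty subsets of $D$. The root is $D$ and is not a leaf, and the children of a block partition it. A block may have a single child. In rooted mode, the leaves are single items.

The *inner demands* of a block $K$ are the demands $(u,v,\min\{r_u,r_v\})$ for terminals $u\neq v$ of $K$. In pair mode, we include only those for which $u$ and $v$ occur in a common leaf at or below $K$.

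Every non-leaf block $K$ has a *certificate* $Y_K\subseteq E$, a set $R_K\subseteq V$ of *anchors*, and a *type*. Each type is either *solid* or, in pair mode only, a *ladder* type. We require the following.

* **(H1)** There are at most $L$ levels and $L$ types. Every block has at most $L$ children and $L$ anchors.
* **(H2)** Every set that is deficient in $Y_K$ for an inner demand of $K$ splits $R_K$.
* **(H3)** Let $\mathcal K$ be a set of blocks of one type, and let $Y$ be the union of their certificates.
  * If the type is solid and $S$ is deficient in $Y$ for an inner demand of a block in $\mathcal K$, then $S$ splits the anchors of at most $L$ blocks in $\mathcal K$.
  * If it is a ladder type and $d_Y(S)<\bar r$, then at most $L$ blocks in $\mathcal K$ both have their anchors split by $S$ and contain a pair that $S$ does not separate.

**Theorem 7.** *There is a polylog integer $L$ such that the following holds for all nonnegative costs. Let $F$ be a connected subgraph and $D$ a set of items. In pair mode, suppose that $F$ serves $D$. In rooted mode, suppose that $F$ connects all of $D$ to one vertex. Then at least half of $D$ is covered by polylog many $L$-hierarchies on disjoint subsets of $D$. In each of them, $F$ serves all inner demands and the certificates cost at most $L\cdot c(F)$ in total.*

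We prove this theorem in Section 4. For the rest of this section, let $\Delta$ consist of $0$ and the powers of two in $[1/m,m^2]$, and set
$$\ell=\lceil3\log_2m\rceil,\qquad w=2L^2|\Delta|,\qquad q=4\ell wL^2,\qquad J=4\ell wq^2L^4 .$$
Let $h$ be the least power of two with $h\ge qL^2J$. All these numbers are polylog.

A *budget* is zero or a power of two in $[c_e,2mc_e]$ for some edge $e$. There are polynomially many budgets. Rounding the cost of an edge set up to a budget at most doubles it.

### 3.2 Splitting a Solution

A *state over $Z\subseteq E$* is a tuple $(\mathcal K,Y,Q,P,\beta)$ with the following properties.

* $\mathcal K$ is a list of at most $h$ disjoint non-leaf blocks of some $L$-hierarchy, and $Y\subseteq E$ contains their certificates.
* $Q$ is a set of at most $qL$ vertices. It is split by every set that is deficient in $Y$ for an inner demand of one of these blocks.
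* $Z\cup P$ serves all these inner demands, and $\beta\ge c_Z(Y\cup P)$ is a budget.

We record $r_0$ and the items, inner demands, certificate, anchors, and type of each block, but nothing else about the hierarchy. Hence there are at most $2^{\mathrm{poly}(m)}$ states. A state over $Z$ is also a state over every superset of $Z$.

A state is *splittable over $Z$* if $\mathcal K$ can be partitioned into lost blocks, centered blocks, and batches as follows.

* At most $w(|Q|^2+|\mathcal K|/q)$ blocks are *lost*.
* For each *centered* block, some edge set $H$ with $c_Z(H)\le(h+1)\beta$ connects all its terminals to one vertex. Such blocks occur only in pair mode.
* Each *batch* $\mathcal B_j$ consists of at most $q$ blocks and has an edge set $P_j$ such that $Z\cup Y\cup P_j$ serves their inner demands. Moreover, $\sum_jc_Z(P_j)\le c_Z(P)+\beta/\ell$.

States with $\beta=0$ are splittable into singleton batches, so assume $\beta>0$.

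**A potential.** For $K\in\mathcal K$, $B\supseteq Z$, and $\delta\ge0$, let $\psi_K(B,\delta)$ be the minimum cost of a vector $z\in[0,1]^{P\setminus(B\cup Y)}$ such that
$$\lambda_{(B\cup Y)\vee z}(s,t)\ge r-\delta\qquad\text{for every inner demand $(s,t,r)$ of $K$.}$$
This is a linear program. Its value lies in $[0,\beta]$, is nonincreasing in $B$ and $\delta$, and is convex in $\delta$. Define
$$\Psi(B)=\sum_{K\in\mathcal K}\sum_{\delta\in\Delta}\psi_K(B,\delta),\qquad\eta=\frac{\beta}{10\ell h^2}.$$

We have $\psi_K(Z,0)-\psi_K(Z,\delta)\le\delta\beta$. Indeed, raise every coordinate of $z$ by $\delta$, capped at one. Then every cut either gains $\delta$ or has all its edges of $P$ at capacity one.

Call $K$ *active* if $\psi_K(Z,0)>\eta$. For active $K$, let $\delta_K$ be the smallest power of two with
$$\psi_K(Z,\delta_K)<\psi_K(Z,0)-\eta.\tag{1}$$
Then $\eta/\beta<\delta_K\le2m$, so both $\delta_K$ and $2h\delta_K$ belong to $\Delta$. Inequality (1) fails for $\delta_K/2$, so convexity gives
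$$\psi_K(Z,2h\delta_K)\ge\psi_K(Z,0)-4h\eta.\tag{2}$$

The *label* of a state over $Z$ consists of the mode, $r_0$, $Q$, $\beta$, and the following data for each position in the list $\mathcal K$: the anchors, the type, whether it is solid, whether the block is active, and $\delta_K$. There are at most $2^{\mathrm{polylog}}$ labels.

The next lemma says that capacity beyond nearly minimum cuts can be dropped at a small loss in connectivity.

**Lemma 8 (Localization Lemma).** *Let $\Gamma^-\le\Gamma$ and $z\le\Gamma$ be capacity vectors. Let $W_1,\dots,W_\tau$ be disjoint sets, let $\Omega=V\setminus\bigcup_iW_i$, and let $R\subseteq\Omega$. Suppose that for each $i$ there are $s_i\in W_i$ and $t_i\notin W_i$ with*
$$d_\Gamma(W_i)\le\lambda_{\Gamma^-}(s_i,t_i)+\delta.$$
*Let $(s,t,r)$ be served by $\Gamma^-\vee z$, and suppose that every set deficient for it in $\Gamma^-$ splits $R$. Let $z_\Omega$ be the restriction of $z$ to the edges inside $\Omega$, and let $y=\Gamma^-\vee z_\Omega$. Then $\lambda_y(s,t)\ge r-2\tau\delta$.*

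*Proof.* Let $S$ separate $s$ and $t$. We process $W=W_1,\dots,W_\tau$ in turn. Since $\Gamma^-\le y\le\Gamma$, every set $S'$ that separates $s_i$ and $t_i$ satisfies
$$d_y(W)\le d_y(S')+\delta.\tag{3}$$

Obtain $S^{\rm out}$ from $S$ by moving all of $W$ to the side of $s_i$. Obtain $S^{\rm in}$ from $S$ by moving all of $V\setminus W$ to the side of $t_i$. Both have capacity at most $d_y(S)+\delta$. For example, if $s_i\in S$, then submodularity and (3) give
$$d_y(S\cup W)\le d_y(S)+d_y(W)-d_y(S\cap W)\le d_y(S)+\delta.$$
The other cases follow by complementing $S$ or $W$.

If $S^{\rm out}$ separates $s$ and $t$, replace $S$ by it and continue. Otherwise, we claim that $d_y(S)\ge r-\delta$, which finishes the proof for this cut.

If $S^{\rm in}$ separates $s$ and $t$, the claim holds because $S^{\rm in}$ does not split $R$ and thus has capacity at least $r$. If neither set separates them, then $W$ does, say with $s\in W$. In this case $s_i$ lies on the side of $S$ containing $t$, and $t_i$ lies on the side containing $s$. So (3) applies to $S$. As $W$ does not split $R$, we get $d_y(S)\ge d_y(W)-\delta\ge r-\delta$.

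If the process never stops, the final set $S$ splits no $W_i$, and its capacity has grown by at most $\tau\delta$. Every edge of $\partial S$ that is not inside $\Omega$ lies in some $\partial W_i$. Since $d_\Gamma(W_i)-d_{\Gamma^-}(W_i)\le\delta$, we conclude that $d_y(S)\ge d_{\Gamma^-\vee z}(S)-\tau\delta\ge r-\tau\delta$. ∎

**Lemma 9 (Exchange Lemma).** *Consider $h+1$ states over $Z$ with the same label, not necessarily distinct, indexed by superscripts $a=0,\dots,h$. Let*
$$B^a=Z\cup\bigcup_{a'\ne a}(Y^{a'}\cup P^{a'}).$$
*If $\Psi^a(B^a)\ge\Psi^a(Z)-\eta$ for every $a$, then state $0$ is splittable over $Z$.*

*Proof.* We use the same letter $K$ for the blocks at the same position in all states. By monotonicity, the hypothesis gives
$$\psi_K^a(B^a,\delta)\ge\psi_K^a(Z,\delta)-\eta\qquad\text{for all $a$, all $K$, and all $\delta\in\Delta$.}\tag{4}$$
Each inactive block forms its own batch, at cost at most $2\eta$ by (T2). We may assume that some block is active.

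**One cut per block.** Assign distinct indices $a(K)\ge1$ to the active blocks. For $a=a(K)$, let $z^a$ attain $\psi^a_K(Z,\delta_K)$. Put
$$\Gamma^-=(Z\cup Y^0\cup\dots\cup Y^h)\vee\bigvee_Kz^{a(K)},\qquad\Gamma=\Gamma^-\vee P^0.$$

By (1) and (4), $c(z^a)<\psi^a_K(B^a,0)$. Hence $(B^a\cup Y^a)\vee z^a$ fails to serve some inner demand $(s_K,t_K,r_K)$ of block $K$ in state $a$. This vector dominates $\Gamma$, so
$$r_K-\delta_K\le\lambda_{\Gamma^-}(s_K,t_K)\le\lambda_\Gamma(s_K,t_K)<r_K.\tag{5}$$

In a Gomory–Hu tree of $\Gamma$, choose an edge $e_K$ that induces a minimum $s_K$–$t_K$ cut. Different blocks may choose the same edge. Contract all unchosen edges, call the resulting tree $T$, and call its nodes *cells*. We identify edges of $T$ with their cuts.

The cut $e_K$ is deficient in $Y^{a(K)}$, so it splits both $R_K$ and $Q$. In particular, every leaf cell contains a vertex of $Q$, and $T$ has at most $|Q|$ leaves.

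**Centered blocks.** In pair mode, declare an active block of state $0$ centered if some edge of $T$ separates all its pairs. This edge lies on the Gomory–Hu path of each of these pairs, and $\Gamma$ serves them. Hence $\Gamma$ connects all their terminals to an endpoint of this edge in the uncontracted tree. The support of $\Gamma$ is the required set $H$.

Call the other active blocks *open*. We have the following property.

> $(*)$ Each edge $e_{K'}$ splits the anchors of at most $L$ open blocks of the type of $K'$.

For a solid type, apply (H3) in state $a(K')$, which has the same anchors and types as state $0$. For a ladder type, apply (H3) in state $0$, using $Y^0\le\Gamma$ and $r_{K'}<\bar r$.

**Regions.** For an open block $K$, delete from $T$ all edges $e_{K'}$ that have $\delta_{K'}\le\delta_K$ and do not split $R_K$. The *region* $\Omega_K$ is the component that contains $R_K$. It contains the edge $e_K$. We also regard it as a set of vertices of $G$.

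Let $z$ attain $\psi_K^0(Z,0)$. Apply Lemma 8 to the at most $h$ components of $T-\Omega_K$, with $R=R_K$ and $\delta=\delta_K$. Its hypotheses follow from (5) and (H2). Since $\Gamma^-\le B^0\cup Y^0$, the lemma together with (4) and (2) yields
$$c(z_{\Omega_K})\ge\psi^0_K(B^0,2h\delta_K)\ge c(z)-(4h+1)\eta.$$
Thus the part of $z$ that is not inside $\Omega_K$ costs at most $5h\eta$. By (T2), the inner demands of $K$ are served by $Z\cup Y^0\cup P^0[\Omega_K]$ together with a *patch* of cost at most $10h\eta$.

**Making the regions disjoint.** Fix a cell $x$, a path of $T$ starting at $x$, a type, and a value of $\delta_K$. Consider the open blocks with this type and value whose region contains $x$ and whose edge lies on the path. Let $e_{K'}$ be the one of their edges closest to $x$. It lies in all their regions, so it splits the anchors of all these blocks. By $(*)$, there are at most $L$ of them. Over all types and values, there are at most $w/2$.

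It follows that every cell lies in at most $w|Q|/2$ regions. At most $|Q|$ cells have degree three or more. Declare all blocks whose regions contain such a cell lost.

The remaining cells form disjoint paths, which we arrange in a line. The remaining regions are intervals of this line, and each cell lies in at most $w$ of them. Sort them by their first cell, and divide them into consecutive batches of $q$. For each batch but the first, take the first cell of its first region and declare all blocks whose regions contain it lost. Now regions from different batches are disjoint. In total, at most $w(|Q|^2+|\mathcal K|/q)$ blocks are lost.

Let $P_j$ consist of the sets $P^0[\Omega_K]$ and the patches of the blocks in batch $j$. Including the inactive blocks, the total cost is at most $c_Z(P^0)+10h^2\eta=c_Z(P^0)+\beta/\ell$. ∎

**Lemma 10 (Menu Lemma).** *There is a menu with $|\mathcal M(Z)|\le2^{\mathrm{polylog}}$ that has the following properties.*

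1. *For every demand that $E$ serves, $\mathcal M(Z)$ contains a cheapest superset of $Z$ that serves it.*
2. *For every state over $Z$ with budget $\beta$, some sequence of polylog many menu steps, each of cost at most $h\beta$, leads to a set over which the state is splittable.*

*Proof.* The first property needs polynomially many sets.

For the second, fix $Z$ and a label. Say that $B\supseteq Z$ *improves* a state if $\Psi(B)<\Psi(Z)-\eta$. Let $\mathcal U$ be a nonempty set of unsplittable states with this label, and draw $h+1$ members independently and uniformly. By Lemma 9, some state $a$ is improved by $B^a$. By symmetry, this happens for $a=0$ with probability at least $1/(h+1)$.

As $B^0$ is independent of state $0$, some fixed $B$ with $c_Z(B)\le h\beta$ improves a $1/(h+1)$ fraction of $\mathcal U$. Start with all unsplittable states, add such a set to $\mathcal M(Z)$, remove the improved states, and repeat. Since there are at most $2^{\mathrm{poly}(m)}$ states, polynomially many sets per label suffice.

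Now follow improving steps as long as the given state is unsplittable. Its label may change, but $\beta$, $\eta$, and the function $\Psi$ do not. Since $0\le\Psi\le h|\Delta|\beta$, there are at most $10\ell h^3|\Delta|$ steps. ∎

### 3.3 Descending a Hierarchy

From now on, all plans use the menu of Lemma 10.

**Lemma 11.** *Consider an $L$-hierarchy on $D$ and sets $Z,F\subseteq E$. Suppose that $F$ serves all inner demands and that $\sum_Kc_Z(Y_K)\le L\cdot c_Z(F)$. In rooted mode, suppose also that $F$ connects $D$ to a vertex $p$. Then there is a plan from $Z$ of polylog depth and cost at most $\mathrm{polylog}\cdot c_Z(F)$ with the following property.*

* *In rooted mode, at least half of the terminals in $D$ are each connected to $p$ by some $Z_\nu$.*
* *In pair mode, at least half of $D$ is covered by* exported *blocks. Each of them has a node $\nu$ and an edge set $H$ that connects all its terminals to one vertex. The costs $c_{Z_\nu}(H)$ sum to at most $\mathrm{polylog}\cdot c_Z(F)$.*

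*Proof.* Let $\mathcal F_i$ consist of the topmost blocks that are leaves or have at most $|D|/J^i$ items. Each level has at most $J^i$ larger blocks, so $|\mathcal F_i|\le L^2J^i$ by (H1). Likewise, at most $L^2J$ members of $\mathcal F_{i+1}$ lie at or below a non-leaf member of $\mathcal F_i$. As $|D|<2^\ell$, all members of $\mathcal F_\ell$ are leaves.

A *task* of stage $i$ is a triple $(\nu,\mathcal B,P)$. Here $\nu$ is a node of the plan, $\mathcal B$ is a nonempty set of at most $q$ non-leaf members of $\mathcal F_i$, and $Z_\nu\cup P$ serves their inner demands. Different tasks of a stage have different blocks.

In rooted mode, the *leader* of a block is a terminal of largest degree in it. We also require that $Z_\nu$ connects the leaders of the blocks in $\mathcal B$ to $p$. Then $Z_\nu\cup P$ connects all their terminals to $p$.

Stage $0$ has one task, with $\mathcal B=\{D\}$ and $P=F$. In rooted mode, we first connect its leader by one menu step. A task of stage $i$ is processed as follows.

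1. Take the at most $h$ members of $\mathcal F_{i+1}$ at or below $\mathcal B$. In rooted mode, connect their leaders to $p$ by successive menu steps, each of cost at most $c_{Z_\nu}(P)$. This takes care of the leaves among them. In pair mode, export these leaves with $H=Z_\nu\cup P$, which connects the terminals of a leaf to one of largest degree.
2. Let $\mathcal K$ list the non-leaf blocks from Step 1. Let $Y$ be the union of the certificates of $\mathcal B\cup\mathcal K$, and let $Q$ be the union of the anchors of $\mathcal B$. Let $\beta$ be $c_{Z_\nu}(Y\cup P)$ rounded up to a budget. By (H2), this is a state. Extend the plan by Lemma 10 to a node $\nu'$ over whose set it is splittable.
3. Drop the lost blocks, export the centered ones at $\nu'$, and create a task $(\nu',\mathcal B_j,Y\cup P_j)$ of stage $i+1$ for each nonempty batch.

Let $a_i$ be the sum of $c_{Z_\nu}(P)$ over the tasks of stage $i$. Different tasks of a stage use certificates of different blocks. Hence
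$$a_{i+1}\le\Bigl(1+\frac2\ell\Bigr)a_i+(h+2)L\cdot c_Z(F).$$
Thus $a_i\le\mathrm{polylog}\cdot c_Z(F)$ for all $i\le\ell$, and the same holds for the sum of all budgets. The menu steps and exports of a task cost at most polylog times its budget. Each stage adds polylog depth.

Stage $i$ has at most $|\mathcal F_i|$ tasks, so the number of items that it loses is at most
$$\frac{|D|}{J^{i+1}}\cdot w\Bigl(q^2L^2|\mathcal F_i|+\frac{|\mathcal F_{i+1}|}q\Bigr)\le|D|\,w\Bigl(\frac{q^2L^4}J+\frac{L^2}q\Bigr)=\frac{|D|}{2\ell}.$$
Over all $\ell$ stages, at most half of $D$ is lost. ∎

*Proof of Theorem 4.* First suppose that $H$ connects a set of terminals to $p$, and let $Z\subseteq E$. Apply Theorem 7 in rooted mode to the component of $H$ containing $p$, with costs $c_Z$, and then apply Lemma 11. This takes care of a quarter of the terminals. Repeat $O(\log m)$ times and identify the roots of the plans. We obtain a plan from $Z$ of polylog depth and cost at most $\mathrm{polylog}\cdot c_Z(H)$ in which every one of the terminals is connected to $p$.

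Now let $F$ be given. Its components can be treated separately. The same repetition in pair mode gives a plan from $\emptyset$ in which every pair served by $F$ belongs to an exported block. For each exported block, attach the rooted plan for its terminals below its node. The result is a junction plan with the required depth and cost. ∎

## 4 Constructing Hierarchies

In this section, we prove Theorem 7. We write $d=d_F$. After dividing $D$ into $O(\log m)$ sets, we may assume that all its terminals have degrees in $[r_0,\bar r)$.

We first build the tree of blocks. While verifying (H3), we assume that certificates are subsets of $F$ containing certain *mandatory* edges, and that the anchors of a block are among its terminals. Section 4.3 provides such certificates, and Section 4.4 reduces the numbers of children.

### 4.1 Atoms and Ladders

We partition the items into *atoms*. Each atom $A$ has a set $W_A$ that contains its terminals. These sets are disjoint and satisfy
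$$d(W_A)\le3r_0,\qquad\lambda_{F[W_A]}(u,v)\ge r_0/16\quad\text{for all terminals $u,v$ of $A$.}\tag{6}$$
In rooted mode, the atoms are the single terminals $u$, with $W_A=\{u\}$. The rest of this subsection concerns pair mode.

**Runs.** Take a Gomory–Hu tree of $F$, contract its edges of weight at least $\bar r$, and root it. Decompose it into heavy paths, so that every node has $O(\log m)$ light edges above it.

Assign each pair to the heavy path containing the top node of its tree path. The intersection of these two paths is the *span* of the pair. Divide $D$ according to the number of light edges above the assigned heavy path, and consider one of the resulting sets. Its heavy paths have disjoint subtrees.

Cut these heavy paths at their edges of weight less than $r_0/4$, and call the parts *runs*. Each span lies in a run. For a subpath $I$ of a run, let $W_I$ consist of the vertices in the nodes of $I$ and in the subtrees attached to them by light edges. Then $d(W_I)<2\bar r=3r_0$. If $I$ is a whole run, then $d(W_I)<\bar r+r_0/4=7r_0/4$.

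**Lanes.** The terminals of the pairs with span in $I$ lie in $W_I$ and are pairwise $r_0/4$-connected in $F$. Partition them into *lanes*, the classes of the relation $\lambda_{F[W_I]}\ge r_0/16$.

There are at most $24$ lanes. Indeed, suppose that there are $j\ge2$, and choose a terminal from each. Using $j-1$ small cuts, we can partition $W_I$ into $j$ sets, each containing a chosen terminal, with fewer than $jr_0/16$ edges between them. Summing their boundaries in $F$ gives $jr_0/4\le jr_0/8+3r_0$.

For a whole run, the two terminals of a pair lie in the same lane. This is because at most $d(W_I)/2<7r_0/8$ of their edge-disjoint paths leave $W_I$. After dividing $D$ into $24$ further sets, the pairs of each run use one lane. They form an atom with $W_A=W_I$, and (6) holds.

**The blocks below an atom.** Halve its run recursively. For each resulting subpath $I$ and each ordered pair of its lanes, the pairs $(s,t)$ with span in $I$ and with $s$ and $t$ in these lanes form a block. Its ladder type consists of the recursion depth and the indices of the two lanes. Its mandatory edges are $F[W_I]$.

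Lanes of a half of $I$ refine the lanes of $I$, so these blocks are nested. The items of a block that belong to neither half form a leaf below it. If $I$ is a single node, all its items do. The spans of a leaf share a node, so $F$ serves the inner demands of the leaf by (T1).

Blocks of one type have disjoint sets $W_I$. A cut with fewer than $\bar r=24\cdot r_0/16$ of their mandatory edges therefore splits a lane in fewer than $24$ of these blocks. In each other block, it either splits no terminals or separates every pair. This proves (H3) for ladder types.

### 4.2 Thin Blocks

We now build the tree above the atoms. Choose a terminal $z_A$ of each atom, and apply (T5) to $F$.

For a cluster $C$, let $C^+=C\cup\bigcup_{z_A\in C}W_A$. Obtain $\widehat C\subseteq C^+$ from $C$ as follows: for each atom $A$ whose terminals $C$ splits, move all of $W_A$ to the side of $z_A$. Among the terminals of $D$, the set $\widehat C$ contains exactly those of the atoms with $z_A\in C$. By (6), each moved atom has at least $r_0/16$ edges of $F[W_A]$ in $\partial C$, so
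$$d(\widehat C)\le49\,d(C).\tag{7}$$

For a non-root cluster $C\ni z_A$, let $\rho(A,C)$ be the minimum of $d(C')$ over the clusters $C'$ with $z_A\in C'\subseteq C$, rounded down to a power of two. Then $\rho(A,C)<\bar r$. Let $K(C,\rho)$ be the union of the atoms with $z_A\in C$ and $\rho(A,C)=\rho$. These sets are nested along the cluster tree.

Set $\Lambda=3600\alpha$. A nonempty set $K(C,\rho)$ is a *thin block* if $d(C)\le\Lambda\rho$. Its type is solid and consists of $\rho$ and the depth of $C$. Its mandatory edges are $F[C^+]$. Its parent is the next thin block above it, or the root $D$ if there is none. The root has certificate $F$ and a solid type of its own.

Every atom is a thin block with $C=\{z_A\}$. In rooted mode it is a leaf. In pair mode, we attach the blocks of Section 4.1 below it.

For a thin block $K=K(C,\rho)$, define
$$\gamma_K=\sum_{C'\subseteq C}d(C')f_{C'}+24\sum_{z_A\in C}F[W_A].$$
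The vectors $\gamma_K$ of one type sum to at most $2\alpha$ on every edge. Each terminal of $K$ can send a unit flow via $z_A$ to $\mu_C$ inside $F[C^+]$, and then on to $\mu_{C^\uparrow}$, with load at most $\gamma_K/\rho$. In particular, any two terminals of $K$ are joined by a unit flow in $F[C^+]$ of load at most $2\gamma_K/\rho$. So they are $\rho/(4\alpha)$-connected in $F$.

A deficient cut may have many more than $\rho$ edges. The next lemma shows that only $O(\rho)$ of them matter to other blocks.

**Lemma 12 (Trimming Lemma).** *Let $K=K(C,\rho)$ be a thin block that is not the only one of its type, and let $F[C^+]\le y\le F$. In pair mode, let $S$ be deficient in $y$ for an inner demand of $K$. In rooted mode, let $d_y(S)<\bar r$. Then there is a set $U$, containing no terminal of another block of this type, such that $d(U)\le98\rho$ and $d_y(S\setminus U)\le196\rho$.*

*Proof.* In rooted mode, every cluster inside $C$ that contains a terminal of $K$ separates two terminals. Hence $\rho>r_0/2$, and $U=\emptyset$ works.

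In pair mode, the demand $(s,t,r)$ belongs to one atom $A$. Choose a cluster $C'$ with $z_A\in C'\subseteq C$ and $d(C')<2\rho$, and let $U=\widehat{C'}$. By (7), $d(U)\le98\rho$.

Since $F$ serves the demand and $s,t\in U$, at least $r-d(U)$ edges of $F[U]$ cross $S$. They have capacity one in $y$, so the other edges of $\partial S$ have total capacity less than $d(U)$. Every edge of $\partial(S\setminus U)$ is one of those or lies in $\partial U$. ∎

To verify (H3) for thin blocks, apply the lemma with $y=Y$. If $S$ splits the anchors of another block $K'\in\mathcal K$, then so does $S\setminus U$. The flow between two separated anchors gives $\gamma_{K'}(Y\cap\partial(S\setminus U))\ge\rho/2$. Hence there are $O(\alpha)$ such blocks.

### 4.3 Certificates

**Lemma 13 (Certificate Lemma).** *Let $K_1,\dots,K_g$ be blocks whose sizes differ by a factor of at most two, and let $X_i$ be the terminal set of $K_i$. Suppose that each $X_i$ is pairwise $\rho$-connected in $F$ and is separated from all other $X_j$ by a cut with at most $\kappa\rho$ edges of $F$, where $\kappa\ge1$. Let $0<\theta<1$. Then there are $Y_i\subseteq F$ and $R_i\subseteq X_i$ with*
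$$\sum_ic(Y_i)=O(\alpha\kappa)\cdot c(F),\qquad|R_i|=O(\alpha\kappa^2/\theta)$$
*that satisfy (H2) after at most a $\theta$ fraction of the items is discarded.*

*Proof.* Apply (T3) to $\bigcup_iX_i$ to obtain $F'$. We construct vectors $y_i$ on $F'$ that leave few disjoint deficient sets, and then choose the anchors at random.

**Pieces.** Divide $X_i$ repeatedly along cuts of capacity less than $\rho/4$, until every part induces a $\rho/4$-connected subgraph of $F'$. Call the parts *pieces*. If there are $j\ge2$, then summing their boundaries gives $j\rho\le j\rho/2+\kappa\rho$. So $X_i$ has at most $2\kappa$ pieces, each with boundary at most $2\kappa\rho$.

Contract all pieces, and draw a spanning tree by (T4). An *$i$-edge* is an edge of $F'$ with exactly one end in $X_i$. A tree edge is *marked for $i$* if it touches $X_i$, or if the $i$-edges contribute more than a $1/(2\alpha)$ fraction of its load. Each tree edge is marked for at most $4\alpha+2$ indices.

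A piece outside $X_i$ is *busy for $i$* if the expected capacity of the $i$-edges whose tree paths visit it exceeds $\rho/16$. Summed over $i$, this expectation is at most $4\alpha\kappa\rho$. So each piece is busy for at most $64\alpha\kappa$ indices.

**The vectors $y_i$.** Every $i$-edge sends its capacity from its end outside $X_i$ along its tree path. The flow stops as soon as it is at a vertex of a busy piece or is about to use a marked edge. In particular, it never reaches $X_i$. It passes through each non-busy piece via a fixed vertex, using two unit flows inside the piece, each of congestion at most $4/\rho$.

Let $\varphi_i$ be the expected load. It is at most half of the capacity on every edge: between pieces because the edges used are unmarked, and inside pieces because they are not busy.

Let $y_i$ equal the full capacity on the edges that touch $X_i$ or lie inside a piece that is busy for $i$. Let $y_i=2\varphi_i$ elsewhere. By the bounds above, $\sum_iy_i$ is at most $O(\alpha\kappa)$ times the capacity.

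**Few disjoint deficient sets.** Let $\pi_i$ be the largest number of disjoint sets that are deficient in $y_i$ for inner demands of $K_i$. For such a set $S$, let $b(S)$ be the capacity of the $i$-edges with both ends in $S$.

The set $S\cap X_i$ is not deficient in $F'$. Its boundary has full capacity in $y_i$ and lies in $\partial S$, except for the edges counted by $b(S)$. Hence the edges of $\partial S$ that do not touch $X_i$ have $y_i$-capacity less than $b(S)$. There are three cases.

* $S$ splits a busy piece. Then $b(S)>\rho/4$, which holds for at most $4\kappa$ disjoint sets.
* $S$ contains a busy piece. The number of such sets is at most the number of busy pieces.
* $S$ avoids all busy pieces. Then it contains an end of a marked edge with probability at least $1/2$. Otherwise, with probability at least $1/2$, all flow starting in $S$ leaves it, and $2\varphi_i(\partial S)\ge b(S)$. So the number of such sets is at most four times the expected number of marked edges.

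There are at most $2\kappa g$ pieces and tree edges. Hence $\sum_i\pi_i=O(\alpha\kappa^2g)$.

**Anchors.** For each terminal $u$ of each item in $K_i$, list the demand $(u,u^*,r_u)$ unless $u=u^*$. Here $u^*$ is a fixed terminal of largest degree in the leaf of the item (pair mode) or in $K_i$ (rooted mode). Draw $j$ entries of this list independently and uniformly, and let $R_i$ be the set of their ends. Call a listed demand *bad* if it has a deficient set in $y_i$ that avoids $R_i$.

Among $j+1$ draws, at most $\pi_i$ are bad with respect to the other $j$, by Lemma 3. By symmetry, the expected fraction of bad entries is at most $\pi_i/(j+1)$. As the blocks have comparable sizes, some $j=O(\alpha\kappa^2/\theta)$ and some choice of samples leave at most a $\theta$ fraction of all items with a bad demand. Discard these items.

After $R_i$ is contracted, $y_i$ serves all listed demands that are not bad. By transitivity, it serves all remaining inner demands, and so does its image in $F$. Applying (T2) in the contracted graph gives $Y_i$. ∎

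We apply the lemma separately to the non-leaf blocks of each type and each of $O(\log m)$ size classes. For ladder types, it applies with connectivity $r_0/4$, the cuts $W_I$, and $\kappa=12$. For thin blocks, it applies with connectivity $\rho/(4\alpha)$, the cuts $\widehat C$, and $\kappa=O(\alpha\Lambda)$.

There are polylog many types, so with $\theta=1/\mathrm{polylog}$ we discard at most half of the items. We remove them from all blocks and delete empty blocks. Anchors are kept, so (H2) and (H3) remain valid.

Finally, we add the mandatory edges, which cost at most $2c(F)$ per type. In rooted mode, we also add to the anchors of every non-leaf block its leader among the remaining terminals.

### 4.4 Bounding the Number of Children

The only remaining problem is that a block may have many thin children.

**Lemma 14 (Regrouping Lemma).** *Let $K^*$ be the root or a thin block, and consider its thin children of one type. All but polylog many of them can be arranged as the leaves of a binary tree of depth $O(\log m)$ with the following property. For each node, some edge set serves all inner demands of the union of the blocks below it, and these sets cost at most $\mathrm{polylog}\cdot c(Y_{K^*})$ in total.*

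*Proof.* Write $Y^*=Y_{K^*}$, and let $C^*$ be the cluster of $K^*$. Let $K_i=K(C_i,\rho)$ be the children, in a depth-first order of the cluster tree. Let $X_i$ be the set of remaining terminals of $K_i$, and let $\mu_i=\mu_{C_i^\uparrow}$. We may assume that there are at least two children. In rooted mode, this gives $\bar r<3\rho$, as in the proof of Lemma 12.

**Routing between children.** Call a cluster *wide* if it lies strictly between some $C_i$ and $C^*$. Such a cluster $C$ does not give a thin block above $K_i$. Hence it does not lower $\rho(A,\cdot)$ for the atoms of $K_i$, and $d(C)>\Lambda\rho$.

The cluster tree therefore gives a unit flow between any $\mu_j$ and $\mu_i$ that uses only the flows $f_C$ of wide clusters. Its load is at most $\alpha/(\Lambda\rho)$. For $u\in X_j$, we obtain a unit flow $f_{u,i}$ from $u$ to $\mu_i$ with load at most $\gamma_{K_j}/\rho+\alpha/(\Lambda\rho)$. All these flows lie in $Y^*$.

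An *$i$-constraint* is a pair $(S,r)$ with $\mu_i(S)\le2/3$ and the following property. In pair mode, $S$ separates an inner demand of $K_i$ with requirement $r$. In rooted mode, $S$ contains a terminal of $X_i$ of degree $r$. A vector $y$ *violates* the constraint if $d_y(S)<r$. Set $b=7200\alpha$.

> **Claim.** Suppose that $F[C_i^+]\le y\le F$ and that $y$ violates an $i$-constraint $(S,r)$. Then there are at most $b$ *blocked* indices $j\ne i$ such that the following holds. For every unblocked $j\ne i$ and every $u\in S\cap X_j$, the flow $f_{u,i}$ puts load at least $1/6$ on the edges $e\in\partial S$ with $y_e<1$.

To see this, take $U$ from Lemma 12. Let $E_0$ consist of $F\cap\partial U$ and the edges $e\in\partial(S\setminus U)$ with $y_e=1$. Then $|E_0|\le300\rho$. Block $j$ if $\gamma_{K_j}(E_0)>\rho/12$, which holds for at most $b$ indices.

For unblocked $j$, the flow $f_{u,i}$ puts load at most $1/12+300\alpha/\Lambda=1/6$ on $E_0$. It puts load at least $1/3$ on $\partial(S\setminus U)$, since $u\in S\setminus U$. The edges of this cut outside $\partial U$ belong to $\partial S$. This proves the claim.

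**Few children are bad.** Call $i$ *bad* if $Y^*$ violates an $i$-constraint $(S_i,r)$. The flows lie in $Y^*$, so by the claim $S_i$ meets at most $b$ other sets $X_j$. We can therefore select a $1/(2b+1)$ fraction of the bad indices so that no selected $S_i$ meets another selected $X_j$.

Lemma 3 makes the selected sets disjoint, keeping in each one the terminal that defines its constraint. Each resulting set contains an anchor of $K^*$. In pair mode, this is (H2). In rooted mode, the set either contains the leader of $K^*$, which is an anchor, or separates its terminal from that leader, and then (H2) applies. So at most $(2b+1)|R_{K^*}|$ indices are bad. Call the others *good*.

In pair mode, $Y^*$ serves the inner demands of every good $K_i$, because one side of each cut has $\mu_i$-measure at most $1/2$. In this mode, call all good indices *free*.

In rooted mode, let $u\in X_i$ and $v\in X_j$ with $i$ and $j$ good. Then
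$$\lambda_{Y^*}(u,v)\ge\min\{r_u,r_v\}.\tag{8}$$
Otherwise, take a smaller cut $S$ with $u\in S$. The flow between $\mu_i$ and $\mu_j$ gives $|\mu_i(S)-\mu_j(S)|\le1/3$. So $(S,r_u)$ is an $i$-constraint or $(V\setminus S,r_v)$ is a $j$-constraint, and $Y^*$ violates it. In this mode, call the $b+1$ good indices with leaders of largest degree *reserves*, and call the other good indices *free*.

**Satisfying the constraints of free children.** Choose a family of $O(b^3\log m)$ index sets such that, for any $i$ and $j$ and any set of at most $b$ other indices, some member contains $i$ and $j$ and none of the others. Such a family exists by a union bound, if each member includes every index independently with probability $1/b$.

For each member $I$, apply (T3) to $Y^*$ and $\bigcup_{j\in I}X_j$ to obtain $F'_I$. For $i\in I$, let $y'_{i,I}\le Y^*$ be the image of the edges of $F'_I$ that touch $X_i$. For each such edge with an end $u\notin X_i$, take $f_{u,i}$ multiplied by the capacity of the edge, and let $y''_{i,I}$ be the sum of these flows. Define
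$$y_i=\min\Bigl\{1,\;F[C_i^+]+\sum_{I\ni i}\bigl(y'_{i,I}+6y''_{i,I}\bigr)\Bigr\}.$$

We bound the cost for a fixed $I$. By (7), the edges of $F'_I$ leaving $X_j$ have capacity at most $49\Lambda\rho$. Those between the children inside a wide cluster $C$ and the children outside it have capacity at most $49\,d(C)$. Hence $\sum_iy''_{i,I}\le O(\alpha\Lambda)\cdot Y^*$, and $\sum_iy'_{i,I}\le2Y^*$. Altogether, $\sum_ic(y_i)\le\mathrm{polylog}\cdot c(Y^*)$.

Suppose that $i$ is free and that $y_i$ violates an $i$-constraint $(S,r)$. Choose $I$ containing $i$ and no blocked index. In rooted mode, let $I$ also contain an unblocked reserve. Then $d_{F'_I}(S\cap X_i)\ge r$. In pair mode, this holds because $Y^*$ serves the separated demand. In rooted mode, it follows from (8) applied to the leader of the reserve.

Let $\xi$ be the capacity in $F'_I$ between $S\cap X_i$ and $S\setminus X_i$. Then $y'_{i,I}(\partial S)\ge r-\xi$. By the claim, $6y''_{i,I}$ adds at least $\xi$ on edges of $\partial S$ where $y_i$ is not truncated. So $d_{y_i}(S)\ge r$, a contradiction. Thus $y_i$ satisfies all $i$-constraints.

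**The binary tree.** Build a balanced binary tree on the free indices in their given order. For a node, let $y$ be the maximum of the vectors $y_i$ below it. In pair mode, $y$ serves the inner demands of the node, since each belongs to one child.

In rooted mode, we also take the maximum with $3\bar r\sum_Cf_C$. Here $C$ ranges over the wide clusters that contain some but not all of the clusters $C_i$ below the node. This vector is at most $9\alpha/\Lambda\le1$. Now every cut with $d_y(S)<\bar r$ satisfies $|\mu_i(S)-\mu_j(S)|\le1/3$ for all $i$ and $j$ below the node. The argument for (8) shows that $y$ serves the inner demands.

Each wide cluster contains a consecutive range of children, so at most two nodes per level use it. As $3\bar r\le d(C)$, the added flows cost $O(\alpha)\cdot c(Y^*)$ per level. Rounding each $y$ by (T2) completes the proof. ∎

*Proof of Theorem 7.* Apply Lemma 14 to every parent and every type of thin children, and insert the binary trees into the hierarchy. The new blocks take the edge sets of the lemma as certificates. They have no anchors and share one new solid type. They have no deficient sets, so (H2) and (H3) hold for them.

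Now the depth and the numbers of children, types, and anchors are polylog. The certificates cost at most $\mathrm{polylog}\cdot c(F)$. We divided $D$ into polylog many sets and kept at least half of each. Choosing $L$ larger than all these bounds proves the theorem. ∎

## 5 Conclusion

Online SNDP admits a polylogarithmic competitive ratio for all requirements, without any loss of connectivity. The same holds when each request offers a choice of endpoints, up to a factor logarithmic in the number of requests.

Our menu is found by exhaustive search, and we do not know whether a polynomial-time algorithm can achieve a comparable ratio. The correct exponent also remains open, and in particular whether $O(\log n)$ is possible [NUW22]. Finally, our rounding is randomized, and it would be interesting to obtain a deterministic algorithm.

## Appendix A: Proof of the Reduction to Plans

*Proof of Proposition 5.* Let $\mathcal T$ be the tree of all sequences of fewer than $\chi$ steps from $\emptyset$. A step is a menu choice or, at most once per sequence, the choice of a center, which creates a junction. Here $\chi$ is polylog and exceeds the depth in Theorem 4. The tree has $M\le2^{\mathrm{polylog}}$ nodes. Every junction plan from that theorem maps to a rooted subtree of $\mathcal T$ of no larger cost. We buy all edges of cost zero at the start.

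**The fractional solution.** A *witness* for a request $(V_1,V_2,r)$ consists of a junction with center $p$ and two nodes $\nu_1,\nu_2$ in its subtree, such that $Z_{\nu_i}$ connects $v_r$ to $p$ for some $v\in V_i$. We identify it with the union of the root paths of $\nu_1$ and $\nu_2$. Buying the sets of these nodes serves the request.

We maintain a nondecreasing vector $x$ on the nodes that, for each request so far, dominates a convex combination of its witnesses. This condition defines an upward-closed polyhedron, so it is a finite system of covering constraints. Variables of cost zero are fixed to one.

Online fractional covering with $M$ variables has a deterministic $O(\log M)$-competitive algorithm [BN09]. By Theorem 4, it keeps the cost of $x$ at most $\mathrm{polylog}\cdot\mathrm{OPT}$.

Let $\bar x_\nu$ be the minimum of $x$ on the root path of $\nu$, or zero if this minimum is less than $1/(2M)$. Replace the subtree of each junction by one copy for every power of two $a\in[1/(8M),1]$. Set $x'_\nu=\min\{\bar x_\nu,a\}$ in copy $a$, and set $x'_\nu=\bar x_\nu$ outside the copies. The vector $x'$ is nondecreasing in time and nonincreasing along root paths. Its positive entries are at least $1/(8M)$, and it costs $O(\log M)$ times as much as $x$.

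Consider the convex combination for a request. Discard the witnesses containing a node with $x_\nu<1/(2M)$, which have total weight at most $1/2$. Then discard the junctions whose remaining weight is less than $1/(4M)$. Round the weight of each other junction down to a power of two $a$, and *use* its copy $a$.

We obtain a flow of value at least $1/8$ from the root to the used junctions that respects the node capacities $x'$. A used junction has $x'$-value exactly $a$. For each $i\in\{1,2\}$, its subtree supports a flow of value $a$ to nodes that qualify as $\nu_i$.

**Rounding.** Draw independent uniform thresholds $\theta_\nu\in(0,1]$ once. The root is always *live*. A child $\nu$ of $\nu'$ is live if $\nu'$ is live and $\theta_\nu\le x'_\nu/x'_{\nu'}$. At any fixed time, $\nu$ is live with probability $x'_\nu$. We buy $Z_\nu$ when $\nu$ first becomes live.

A node may cease to be live and become live again. Suppose that $x'$ changes to $x''$ while $x'_\nu>0$. The ratio at a node $u$ grows by a factor of at most $x''_u/x'_u$. So $\nu$ turns live with probability at most $x''_\nu\sum_u\ln(x''_u/x'_u)$, where $u$ ranges over its root path.

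Summing over time, $\nu$ is ever live with probability at most $1+\chi\ln(8M)$ times its final value. Hence one rounding costs at most $\mathrm{polylog}\cdot\mathrm{OPT}$ in expectation.

**The success probability.** We use the second-moment argument for the rounding of [GKR00]. Consider a flow of value $\phi$ from the root that respects $x'$ and delivers $\phi_\nu$ to each target $\nu$. Let $X$ be the sum of $\phi_\nu/x'_\nu$ over the live targets. Then $\mathbb E[X]=\phi$ and
$$\mathbb E[X^2]=\sum_{\nu,\nu'}\frac{\phi_\nu\phi_{\nu'}}{x'_{\mathrm{lca}(\nu,\nu')}}\le\chi\phi.$$
So some target is live with probability at least $\phi/\chi$.

Thus some used junction is live with probability at least $1/(8\chi)$. Choose one without looking at the thresholds below it. After scaling by $1/a$, the same bound shows that a node qualifying as $\nu_i$ is live with probability at least $1/\chi$, for each $i$. Both events are decreasing in the thresholds, so they are positively correlated by Harris' inequality. The request is therefore served with probability at least $1/(8\chi^3)$.

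When the $j$-th request arrives, we start new independent roundings until $\lceil16\chi^3\ln(j+1)\rceil$ are running. All of them fail with probability at most $(j+1)^{-2}$. In that case, we buy a cheapest solution for this request alone, which costs at most $\mathrm{OPT}$. The total expected cost is at most $\mathrm{polylog}\cdot\log(N+1)\cdot\mathrm{OPT}$. ∎
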